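# Gaussian fluctuations of the Lempel–Ziv parsings for Markov and Gibbs sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c_n$ be the number of phrases in the LZ77 or LZ78 parsing of $n$ letters from a stationary source of entropy $h$. For every irreducible aperiodic Markov source of finite order, and more generally for every Hölder Gibbs source, we prove that
$$(c_n-\mathbb Ec_n)\log n=-\log P(X_1^n)-nh+O\big(\sqrt{n/\log n}\big)\quad\text{in every }L^p .$$
Unless the source has maximal entropy, this gives the asymptotic variance of $c_n$, a functional central limit theorem and a law of the iterated logarithm. For LZ78 it extends the central limit theorem from memoryless to Markov sources, a problem open since 1995. For LZ77 the result appears to be new even for memoryless sources.

## 1. Introduction

Wyner and Ziv [WZ] introduced return and waiting times into information theory to explain why the Lempel–Ziv algorithms work. The fluctuations of a single return time are now well understood. Central limit theorems were proved in [Ko98, CGS], and Cuneo and Raquépas [CR] proved a full large deviation principle.

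A single return time is a wasteful entropy estimator: with $n$ letters of data, its random error has order $(\log n)^{-1/2}$. The estimator used in practice is $c_n\log n/n$. It chains together about $n/\log n$ matches, each starting where the last one ended, against a dictionary built from the same data. This paper determines its fluctuations.

### 1.1 Setting

Both algorithms cut $X_1X_2\cdots$ into consecutive phrases. When $t$ letters have been parsed, the next phrase is the shortest nonempty prefix of $X_{t+1}X_{t+2}\cdots$ that is new in the following sense.

* **LZ78** [ZL78]: it is not an earlier phrase.
* **LZ77**, with unbounded window [LZ76, ZL77]: it has no occurrence starting at one of the positions $1,\dots,t$. We also treat the variant in which it has no occurrence inside $X_1^t$.

Let $c_n$ be the number of complete phrases in $X_1^n$.

Fix a finite alphabet $\mathcal A$ and a topologically mixing subshift of finite type with more than one point, defined by forbidden words of length $k+1\ge2$. A *past* is an admissible left-infinite sequence $z$. A stationary process $(X_t)_{t\in\mathbb Z}$ on this subshift is a **Hölder source** if $g(a|z)=\mathbb P(X_1=a\mid X_{-\infty}^0=z)$ has a version that is positive exactly when $za$ is admissible and, for some $\theta<1$,
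$$|\log g(a|z)-\log g(a|z')|\le C\theta^{2j}$$
whenever $za$ is admissible and $z,z'$ share their last $j\ge k$ letters.

These are the Gibbs measures of Hölder potentials [Bo]. Apart from constant sequences, they include all irreducible aperiodic Markov chains of any order, with zero transitions allowed. They also include hidden Markov sources whose finite hidden transition matrix is positive.

Write $P(w)=\mathbb P(X_1^{|w|}=w)$ and
$$\iota_t=-\log g(X_t|X_{-\infty}^{t-1}),\qquad I_n=\sum_{t=1}^n\iota_t=-\log P(X_1^n)+O(1).$$
Put $h=\mathbb E\iota_1$ and $\sigma^2=\lim\operatorname{Var}(I_n)/n$. Then $\sigma=0$ only for the measure of maximal entropy of the subshift [PP].

### 1.2 Results

**Theorem 1.** For every Hölder source, each of the parsings above, and every $p<\infty$,
$$\Big\|\max_{m\le n}\big|(c_m-\mathbb Ec_m)\log n-(I_m-mh)\big|\Big\|_p\le C_p\sqrt{\frac n{\log n}}\qquad(n\ge2).$$
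Moreover, $hn/\mathbb Ec_n$ equals $\log n+O(1)$ for LZ77 and $\log n-\log\log n+O(1)$ for LZ78.

**Corollary 2.** Suppose $\sigma>0$. For each parsing:

1. $\operatorname{Var}c_n\sim\sigma^2n/\log^2n$, and $(c_n-\mathbb Ec_n)/\sqrt{\operatorname{Var}c_n}$ converges to $\mathcal N(0,1)$ in law and with all moments.
2. The process $(c_{\lfloor nt\rfloor}-\mathbb Ec_{\lfloor nt\rfloor})\log n/(\sigma\sqrt n)$, $0\le t\le1$, converges in law to Brownian motion.
3. Almost surely, $\limsup_n\pm(c_n-\mathbb Ec_n)\log n/\sqrt{2n\log\log n}=\sigma$.

In addition, let $\Lambda_n=\log2\sum_{i\le c_n}\lceil\log_2(|\mathcal A|i)\rceil$ be the LZ78 code length in nats. The pointwise redundancy $\Lambda_n+\log P(X_1^n)$ differs from its mean by $O(\sqrt{n/\log n})$ in every $L^p$.

Thus the universal estimator $c_n\log n/n$ has the same asymptotic variance as $-\frac1n\log P(X_1^n)$, which requires knowledge of the source.

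### 1.3 Previous results

For LZ78, Aldous and Shields [AS] proved asymptotic normality for the fair coin, at scale $\sqrt{n/\log^3n}$. In that case $I_n=nh$, so the error term in Theorem 1 cannot be improved in general.

Jacquet and Szpankowski [JS95] settled Ziv's conjecture by proving the central limit theorem for memoryless sources. For Markov sources, the average profile was studied in [JST], and the redundancy and deviation bounds in [Sa97, JS20]. Limit laws are known for digital trees built from *independent* Markov strings; see [LNS] and the thesis of Leckey cited there. However, [JS20] shows that this model is not equivalent to LZ78, and states that "despite several attempts" the Markov central limit theorem "is still open". (We know of earlier unpublished work on the question by Leckey, Neininger and Wormald, but have not seen it.)

For LZ77 and its fixed-database version, redundancy bounds and laws of single phrase lengths are known [Sa98, Wy]. We know of no limit law or variance asymptotics for $c_n$. For the related Ziv–Merhav parsing, laws of large numbers beyond the Markov case are proved in [BGPR].

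Our results have two limits. When $\sigma=0$, Theorem 1 gives $\operatorname{Var}c_n=O(n/\log^3n)$ but no limit law. Also, we centre at the exact mean, which we compute only to the precision stated.

### 1.4 Method

Section 3 proves an averaging principle: if the dictionaries are concentrated in a suitable sense, then the number of phrases is almost determined by the information they carry. Section 4 verifies this concentration for LZ77 using waiting times. Section 5 treats LZ78, where the dictionary depends on the parsing itself. There we couple it to a mean-field tree and prove a pathwise comparison estimate.

Several ingredients are borrowed. Counting phrases by their information goes back at least to [ZM, Sa97]. Correctors for a fixed dictionary appear in [SG]. The continuous-time embedding is modelled on [AS].

## 2. Preliminaries

Let $\mathcal L$ be the set of admissible words, including the empty word $\varnothing$, and let $S=\mathcal L\cap\mathcal A^k$. Write $u\le v$ if $u$ is a prefix of $v$, and $u^-$ for $u$ without its last letter. A *ray* is the set of prefixes of an infinite word.

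Let $P_z$ be the law of the future given the past $z$, and put $f_z(w)=P_z(w)/P(w)$ for $w\in\mathcal L$. The *weight* of a set of words is $|D|_P=\sum_{w\in D}P(w)$.

Constants $c,C>0$ depend only on the source and on moment orders. We write $Y=O_*(y)$ if $\|Y\|_p\le C_py$ for every $p<\infty$. Such bounds can be multiplied, by Hölder's inequality.

We use the following standard facts, for some $\rho<1$.

* **(G1)** If $zw$ is admissible then $c\le f_z(w)\le C$; otherwise $f_z(w)=0$. Positive values of $g$ are at least $c$, and $P(w)\ge cP(w^-)$ for nonempty $w\in\mathcal L$.
* **(G2)** If $z,z'$ share their last $j\ge k$ letters, then $P_{z'}(w)=P_z(w)e^{O(\theta^j)}$. Also $|f_z(w)-f_z(w^-)|\le C\theta^{2|w|}$.
* **(G3)** $P_z(w)\le C\rho^{|w|}$, and hence $P(uw)\le C\rho^{|w|}P(u)$.
* **(G4)** Under $P_z$, the law of $X_{j+1}^\infty$ is within $C\rho^j$ of the stationary law in total variation.
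* **(G5)** $\iota_t-h=d_t+\zeta_{t-1}-\zeta_t$, where $\zeta_t$ is bounded and the $d_t$ are bounded stationary ergodic martingale differences of variance $\sigma^2$.

Facts (G1) and (G2) follow by summing the Hölder bound along $w$, and by noting that $P(wa)/P(w)$ is an average of values $g(a|z'w)$. Fact (G3) holds because every admissible path meets a choice within boundedly many steps. Facts (G4) and (G5) follow from the spectral gap of the transfer operator [Bo, PP].

By (G3), the part of a ray from $u$ onward has weight at most $CP(u)$, and $\sum_{v\le u}1/P(v)\le C/P(u)$.

We also use the Burkholder–Rosenthal inequality [HH]. For martingale differences $d_i$ and $p\ge2$,
$$\mathbb E\max_j\Big|\sum_{i\le j}d_i\Big|^p\le C\,\mathbb E\Big(\sum_i\mathbb E[d_i^2|\mathcal F_{i-1}]\Big)^{p/2}+C\sum_i\mathbb E|d_i|^p.\tag{2.1}$$
The right side is at most $C(\sum_i\|d_i\|_p^2)^{p/2}$. In particular, $\max_{m\le n}|I_m-mh|=O_*(\sqrt n)$.

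**Lemma 3.** There is $0<\kappa<\min_SP$ such that, for all $0<y\le\kappa$, all pasts $z$ and all $s,s'\in S$,
$$\sum\{P_z(u):\ u\text{ begins with }s,\text{ ends with }s',\ \kappa y\le P(u)\le y\}\ \ge\ \kappa P_z(s).$$

*Proof.* Read a $P_z$-sample up to its first prefix $v$ with $P(v)\le y$. Then $|v|>k$ and $P(v)\ge cy$, and $v$ begins with $s$ with probability $P_z(s)$. By mixing, $v$ has an admissible extension $u$ by a fixed number of letters that ends with $s'$. This extension lowers $P$ and $P_z$ by at most a constant factor, and distinct $v$ give distinct $u$. ∎

## 3. An averaging principle

A *dictionary* is a prefix-closed set $D\subset\mathcal L$ of finite weight that contains $\varnothing$. Its boundary is $\partial D=\{u\in\mathcal L\setminus D:u^-\in D\}$. Almost every $P_z$-sample has exactly one prefix in $\partial D$, called its *exit word*.

Consider a general parsing. Let $\tau_0=0$, let $\tau_i$ be the position where phrase $i$ ends, and put $z_i=X_{-\infty}^{\tau_i}$. Let $\mathcal F_i$ be the history up to time $\tau_i$. Phrase $i$ is the exit word $w_i$ of the remaining text from an $\mathcal F_{i-1}$-measurable dictionary. Its information is
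$$J_i=I_{\tau_i}-I_{\tau_{i-1}}=-\log P_{z_{i-1}}(w_i).$$

Group the phrases into consecutive blocks $q=1,2,\dots$, so that the block $q(i)$ of phrase $i$ is $\mathcal F_{i-1}$-measurable. Let $N_q$ be the number of phrases in block $q$. Assume that the total length of each block has finite moments.

Suppose that for all large $q$ there are numbers $x_q\in[q,q^3]$ and random dictionaries $\bar D_q$, possibly on a larger probability space, with the following properties.

* **(H1)** $N_q=O_*(q)$, and each dictionary used in block $q$ lies in a union of $Cx_q$ rays.
* **(H2)** $\Delta_q:=\max|D\triangle\bar D_q|_P=O_*(1/q)$, where the maximum is over the dictionaries $D$ used in block $q$.
* **(H3)** Uniformly over deterministic $\chi$ with $|\chi|\le P$, the sum $\sum_{w\in\bar D_q}\chi(w)$ differs from its mean by $O_*(1/q)$.
* **(H4)** $\mathbb P(w\in\bar D_q)\le Cx_qP(w)$ and $\mathbb P(w\notin\bar D_q)\le C/(x_qP(w))$ for $w\in\mathcal L$.
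* **(H5)** For some $s_*\in S$ and every past $z$, $\ \sum_{u\text{ ending with }s_*}\mathbb P(u\in\partial\bar D_q)P_z(u)\ge c$.

**Proposition 4.** Under these assumptions there are deterministic $\eta_q\ge1$ with $\eta_q=\log x_q+O(1)$ such that, uniformly over deterministic $|\gamma_q|\le1$,
$$\max_{j:\,q(j)\le Q}\Big|\sum_{i\le j}\gamma_{q(i)}(J_i-\eta_{q(i)})\Big|=O_*(Q).$$

*Proof.* Finitely many initial blocks contribute $O_*(1)$; put $\eta_q=1$ for them. In Steps 1–3, $q$ is large and we write $x=x_q$ and $\bar D=\bar D_q$.

**Step 1: the information of one phrase.** Let $U$ be the exit word from $\bar D$ of an independent $P_z$-sample, and let $y\ge1$.

If $P(U)\ge y/x$, then the longest prefix of the sample with probability at least $y/x$ lies outside $\bar D$. If $P(U)\le1/(xy)$, then the longest prefix with probability above $1/(xy)$ lies in $\bar D$, and its probability is at most $C/(xy)$. By (H4), both events have probability at most $C/y$. Hence
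$$\sup_z\mathbb E|\log(xP(U))|^p\le C_p.\tag{3.1}$$
Averaging over $z$ and applying Jensen's inequality gives $\sum_{u\in\partial\bar D}P(u)|\log(xP(u))|^p=O_*(1)$.

Now fix a dictionary $D$ used in block $q$, and let $U'$ be the exit word from $D$. If $P(U')\le1/(xy)$, then the sample passes through the first word of probability at most $C/(xy)$ on one of the rays in (H1). This has $P_z$-probability at most $C/y$.

In the other direction, $\log(xP(U'))\le3\log q$ always. Moreover, $U'=U$ unless the sample has a prefix in $D\triangle\bar D$, which has $P_z$-probability at most $C\Delta_q$.

By (G1) and (H2), for each $p$ there is therefore $V_q=O_*(1)$ such that
$$\mathbb E\big[|J_i-\log x_q|^p\mid\mathcal F_{i-1}\big]\le V_q\quad\text{for all }i\text{ in block }q.\tag{3.2}$$

**Step 2: a corrector.** For a function $\varphi$ on pasts, let $[\varphi]$ be the least constant such that $|\varphi(z)-\varphi(z')|\le[\varphi]\theta^j$ whenever $z,z'$ share their last $j\ge0$ letters. With $\pi(u)=\mathbb P(u\in\partial\bar D)$, define
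$$K\varphi(z)=\sum_u\pi(u)P_z(u)\varphi(zu),\qquad H(z)=-\sum_u\pi(u)P_z(u)\log P_z(u).$$
Then $K$ is a Markov operator. By (3.1), (G1) and (G2), $|H-\log x|\le C$ and $[H]\le C$.

Put $\varepsilon=\sup_z\sum_u\pi(u)P_z(u)\theta^{|u|}$. By (H4), $\pi(u)\to0$ for each fixed $u$ as $q\to\infty$, so $\varepsilon\to0$. By (G2),
$$[K\varphi]\le C\operatorname{osc}\varphi+\varepsilon[\varphi],\qquad\text{and hence}\qquad[K^2\varphi]\le2C\operatorname{osc}\varphi+\varepsilon[\varphi].$$

If $z,z'$ both end with $s_*$, the laws $\pi(u)P_z(u)$ and $\pi(u)P_{z'}(u)$ have a common part of mass at least $c$. In that case
$$|K\varphi(z)-K\varphi(z')|\le(1-c)\operatorname{osc}\varphi+\varepsilon[\varphi].$$
By (H5), one step of $K$ from any past ends with $s_*$ with probability at least $c$. Hence
$$\operatorname{osc}K^2\varphi\le(1-c^2)\operatorname{osc}\varphi+\varepsilon[\varphi].$$

For a small fixed $\beta>0$ and all large $q$, the operator $K^2$ thus contracts $\operatorname{osc}\varphi+\beta[\varphi]$ by the factor $1-c^2/2$. This is a complete norm on Hölder functions modulo constants, so $1-K$ has a uniformly bounded inverse there. We obtain a function $\varphi_q$ and a number $\eta_q$ with
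$$H+K\varphi_q-\varphi_q=\eta_q,\qquad\sup|\varphi_q|+[\varphi_q]\le C.\tag{3.3}$$
In particular $\eta_q=\log x+O(1)$.

**Step 3: the drift.** For a dictionary $D$ with exit word $U$, let $R_D(z)$ be the $P_z$-expectation of $\varphi_q(zU)-\varphi_q(z)-\log P_z(U)$. Telescoping letter by letter gives
$$R_D(z)=\sum_{w\in D}\chi_z(w),\qquad\chi_z(w)=P_z(w)\psi(zw),$$
where
$$\psi(z)=\sum_ag(a|z)\big(\varphi_q(za)-\log g(a|z)\big)-\varphi_q(z).$$
We have $|\chi_z|\le CP$, and $|\chi_z-\chi_{z'}|\le C\theta^jP$ if $z,z'$ share their last $j$ letters. By (3.3), $\mathbb ER_{\bar D}(z)=\eta_q$ for every $z$.

For each admissible word choose a past ending with it. Approximate $z$ successively by the pasts chosen for its suffixes of lengths $0,1,2,\dots$. At step $j$ there are at most $|\mathcal A|^{j+1}$ possible increments of the continuous function $R_{\bar D}$. Each is $O_*(\theta^j/q)$ by (H3). For $p$ so large that $|\mathcal A|^{1/p}\theta<1$, it follows that
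$$\Big\|\sup_z|R_{\bar D}(z)-\eta_q|\Big\|_p\le\frac Cq\sum_{j\ge0}|\mathcal A|^{(j+1)/p}\theta^j\le\frac Cq .$$
Also $|R_D-R_{\bar D}|\le C|D\triangle\bar D|_P$. By (H2), the supremum of $|R_D(z)-\eta_q|$ over all $z$ and all $D$ used in block $q$ is $O_*(1/q)$.

**Step 4: summation.** For $i$ in block $q$, put
$$\xi_i=J_i-\eta_q+\varphi_q(z_i)-\varphi_q(z_{i-1}).$$
The $\varphi_q$ terms telescope within each block, so they contribute $O(Q)$ in total. By Step 3, the terms $|\mathbb E[\xi_i|\mathcal F_{i-1}]|$ of block $q$ sum to $N_q\cdot O_*(1/q)=O_*(1)$.

What remains is a martingale. By (3.2), the sums of the conditional second and $p$-th moments of its increments are each at most
$$C\sum_{q\le Q}N_q(1+V_q)=O_*(Q^2).$$
By (2.1), its maximum is $O_*(Q)$. ∎

## 4. LZ77

Let $W_t$ be the set of words occurring in $X_1^t$. A phrase starting after position $t$ uses the dictionary $W_t$ if overlaps are forbidden. If they are allowed, it uses the set $W_t^+\supset W_t$ of admissible prefixes of the $t$ periodic words $(X_i^t)^\infty$, $1\le i\le t$. In both cases the dictionary lies in a union of $t$ rays, or equals $\{\varnothing\}$ when $t=0$.

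### 4.1 Waiting times and concentration

The first lemma removes, for our sources, a factor $|w|$ from the waiting-time bound [CR, Lemma 3.1]. Bounds of this kind are known [Ab]; we include the short proof.

**Lemma 5.** $\mathbb P(w\notin W_t)\le Ce^{-ctP(w)}$ for all $w\in\mathcal L$.

*Proof.* By (G1) and (G4), there is a constant $r$ such that, under any $P_z$, the word $w$ starts at any given position after $r$ with probability comparable to $P(w)$.

Let $N$ count the occurrences starting in the first $\lceil1/P(w)\rceil$ positions after $r$. A pair of occurrences at distance $d$ has probability at most $C\rho^dP(w)$ if $d<|w|$, and at most $CP(w)^2$ otherwise. So $N$ has mean at least $c$ and second moment at most $C$, which gives $P_z(N\ge1)\ge c$.

This event involves at most $C/P(w)$ letters, by (G3). Iterate over consecutive intervals of that length. ∎

Put $M_t=\max\{P(w):w\notin W_t\}$. At most $Ct$ words have probability above $t^{-3/4}$, so
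$$\mathbb P(M_t>t^{-3/4})\le Cte^{-ct^{1/4}}.\tag{4.1}$$

For large $t$, let $L\asymp\log t$ be the least integer with $\rho^L\le t^{-2}$. For an interval $B\subset[1,t]$, let $W_t^B$ be the set of words with an occurrence in $X_1^t$ that avoids $B$.

**Lemma 6.** If $|B|\le t/2$, then $|W_t\setminus W_t^B|_P=O_*((|B|+L)/t)$.

*Proof.* The words of $W_t$ longer than $L$ have total weight at most $Ct\rho^L\le C/t$. Every other word of $W_t\setminus W_t^B$ is a prefix of $X_i^{i+L-1}$ for one of the at most $|B|+L$ intervals $[i,i+L)$ that meet $B$.

Choose an interval $B'\subset[1,t]$ of length at least $t/5$ at distance more than $L$ from $B$. Let $Y_i$ be the weight of the prefixes of $X_i^{i+L-1}$ that do not occur in $B'$. It suffices to show that $Y_i=O_*(1/t)$.

By (G1), the joint law of the letters in two disjoint intervals is at most $C$ times the product law. We may therefore treat them as independent. If $Y_i>Cy$, then the longest prefix of $X_i^{i+L-1}$ with probability at least $y$ does not occur in $B'$. By Lemma 5, $\mathbb P(Y_i>Cy)\le Ce^{-cty}$. ∎

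**Lemma 7.** If $|\chi|\le P$, then $\Phi=\sum_{w\in W_t}\chi(w)$ satisfies $\Phi-\mathbb E\Phi=O_*(\sqrt{\log t/t})$.

*Proof.* Let $\mathcal G_j$ be generated by $X_1^{jL}$. Let $\Phi_j$ be the same sum taken over $W_t^B$, where $B=((j-1)L,(j+1)L]\cap[1,t]$.

Then $|\Phi_j|\le t+1$, and $\Phi_j$ does not depend on the letters in $B$. By (G4), $\mathbb E[\Phi_j|\mathcal G_j]$ is within $Ct\rho^L$ of a $\mathcal G_{j-1}$-measurable variable. Lemma 6 gives
$$\|\mathbb E[\Phi|\mathcal G_j]-\mathbb E[\Phi|\mathcal G_{j-1}]\|_p\le2\|\Phi-\Phi_j\|_p+C/t\le CL/t .$$
There are $\lceil t/L\rceil$ such differences. Apply (2.1). ∎

**Lemma 8.** There is $s_*\in S$ such that the inequality in (H5) holds for $W_t$, for all large $t$.

*Proof.* Choose $s\in S$ with two admissible continuations $a\ne a'$, and let $s_*$ be the last $k$ letters of $sa$. Let $v$ be a word that ends with $s$, has no period $\le d_0$, and satisfies $\kappa\varepsilon/t\le P(v)\le\varepsilon/t$. Then $|v|=O(\log t)$.

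Let $N$ and $N'$ count the occurrences of $v$ and $va'$ in $X_1^t$. If $N=N'=1$, then $va\in\partial W_t$. Since $\mathbf 1_{\{N=N'=1\}}\ge N'-N(N-1)$, the pair bounds in the proof of Lemma 5 give
$$\mathbb P(va\in\partial W_t)\ge tP(v)\big(c-C\rho^{d_0}-C\varepsilon\big).$$
Fix $d_0$ large and $\varepsilon$ small, so that this is at least a positive constant.

Words with a period $\le d_0$ lie on boundedly many rays. Those with $P(v)\le\varepsilon/t$ therefore have total weight $O(1/t)$. By Lemma 3, summed over the initial word, the words $v$ considered above satisfy $\sum_vP_z(va)\ge c$. ∎

### 4.2 Proof of Theorem 1 for LZ77

Put $t_q=\lfloor q^2\log q\rfloor$, so that $t_{q+1}-t_q\asymp q\log q$. Place phrase $i$ in block $q$ if $t_q\le\tau_{i-1}<t_{q+1}$. Take $x_q=t_q$ and $\bar D_q=W_{t_q}$.

Let $\ell_q$ be the largest length of a phrase in blocks $1,\dots,q$. A union bound over starting positions and rays gives $\mathbb P(\ell_q>\ell)\le Ct_{q+1}^2\rho^\ell$. Hence $\ell_q=O_*(\log q)$.

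Lemmas 7, 5 and 8 give (H3), (H4) and (H5) respectively; the first half of (H4) is a union bound.

If $M_{t_q}\le t_q^{-3/4}$, then every phrase of block $q$ has length at least $c\log q$, by (G1). With (4.1), this gives (H1).

Lemma 6 gives $|W_{t_{q+1}}\setminus W_{t_q}|_P=O_*(1/q)$. For $t_q\le t<t_{q+1}$ we also have
$$|W_t^+\setminus W_t|_P\le C\sum_{i\le t}\min(\rho^{t-i},M_t)\le C(M_{t_q}\log q+1/t_q)=O_*(1/q).$$
This proves (H2).

Given $n$, choose $Q$ with $t_Q\le n<t_{Q+1}$, so that $Q\asymp\sqrt{n/\log n}$. Apply Proposition 4 twice: to the blocks $q\le\sqrt Q$ with $\gamma_q=1/\eta_q$, and to the blocks $\sqrt Q<q\le Q$ with $\gamma_q=c\log Q/\eta_q$. We obtain
$$\max_{m\le n}\Big|c_m-\sum_{i\le c_m}\frac{J_i}{\eta_{q(i)}}\Big|=O_*(Q/\log Q).$$

Put $\eta(t)=\eta_q$ for $t_q<t\le t_{q+1}$. Then $\eta(t)=\log t+O(1)$. Since $|1/\eta_{q+1}-1/\eta_q|\le C/\log^2(q+1)$, the total variation of $1/\eta$ on $[1,n]$ is $O(Q/\log^2Q)$.

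The sum above differs from $\sum_{t\le m}\iota_t/\eta(t)$ only through the last incomplete phrase and the phrases that straddle some $t_q$. The difference is at most $C\ell_Q\,Q/\log^2Q=O_*(Q/\log Q)$.

Finally, (G5), (2.1) and summation by parts give
$$\max_{m\le n}\Big|\sum_{t\le m}(\iota_t-h)\Big(\frac1{\eta(t)}-\frac1{\log n}\Big)\Big|=O_*\Big(\frac{\sqrt n}{\log^2n}+\frac Q{\log^2Q}\Big).$$
With $\alpha_m=\sum_{t\le m}h/\eta(t)$, we have shown that
$$\max_{m\le n}\Big|c_m-\alpha_m-\frac{I_m-mh}{\log n}\Big|=O_*\Big(\frac{\sqrt n}{\log^{3/2}n}\Big).\tag{4.2}$$
Taking expectations shows that $\alpha_m$ can be replaced by $\mathbb Ec_m$. Also $\alpha_n=hn/\log n+O(n/\log^2n)$. ∎

## 5. LZ78

In LZ78 the dictionary decides where phrases end. These endings decide the laws of the next phrases, which in turn build the dictionary. The task is to show that this feedback does not amplify noise.

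### 5.1 Profiles

For $F:\mathcal L\to\mathbb R$, put $\nabla F(v)=F(v)-F(v^-)$ and
$$\|F\|=\max\Big(|F(\varnothing)|,\ \sup_{v\ne\varnothing}\theta^{-|v|}|\nabla F(v)|\Big).$$
Then $\sup|F|\le C\|F\|$.

A *profile* is a function $F=\int f_z\,\nu(dz)$, where $\nu$ is a probability measure on pasts. Thus $P(u)F(u)$ is the law of a random infinite word. By (G1) and (G2), every profile satisfies $F(\varnothing)=1$, $0\le F\le C$ and $|\nabla F(v)|\le C\theta^{2|v|}$. For $u\le v$ it also satisfies
$$F(v)\le CF(u),\qquad\text{and}\qquad F(v)\ge cF(u)\ \text{ if }|u|\ge k.\tag{5.1}$$

For a word $u$, the function $f_u(v)=P(uv)/(P(u)P(v))$ is a profile: take for $\nu$ the law of the past conditioned to end with $u$. Below, expressions with a factor $f_u(v)$ are zero when $uv\notin\mathcal L$.

For a profile $F$ and a finite dictionary $T$, the mean profile after one phrase is
$$\mathcal K(F,T)=\int\sum_{u\in\partial T}P_z(u)f_{zu}\,\nu(dz).$$
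Since $P_z(u)f_{zu}(v)=P(u)f_u(v)f_z(uv)$, we can write
$$\mathcal K(F,T)=\sum_{u\in\partial T}P(u)\big(F(u)f_u+B_uF\big),\qquad B_uF(v)=f_u(v)\big(F(uv)-F(u)\big).\tag{5.2}$$
The linear operator $B_u$ accounts for memory that survives the whole phrase $u$. It satisfies
$$\|B_uF\|\le C\theta^{|u|}\|F\|\ \text{ for all }F,\qquad\|B_uF\|\le CF(u)\ \text{ for profiles }F.\tag{5.3}$$
The first bound follows from
$$\nabla B_uF(v)=\nabla f_u(v)\,\big(F(uv^-)-F(u)\big)+f_u(v)\nabla F(uv).$$
The second follows from $B_uF=\int f_z(u)(f_{zu}-f_u)\,\nu(dz)$.

### 5.2 Two trees with the same clocks

Give each nonempty $u\in\mathcal L$ an independent exponential variable $E_u$ of mean one. By (G3) and Minkowski's inequality,
$$E_u^*:=\sum_{\varnothing\ne v\le u}E_v/P(v)=O_*(1/P(u)).$$

Given a piecewise constant path of profiles $(F_t)$, put $G_t=\int_0^tF_r\,dr$. Define birth times by $b(\varnothing)=0$ and
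$$b(u)=\inf\{t\ge b(u^-):\ G_t(u)-G_{b(u^-)}(u)\ge E_u/P(u)\}.$$
Let $T_t=\{u:b(u)\le t\}$. Each $u\in\partial T_t$ is born at rate $P(u)F_t(u)$, and these rates sum to one. We use this construction twice, with the same variables $E_u$.

**The true tree.** Take an independent past $z_0$ with the stationary law. Let $F_t=f_z$, where $z$ is $z_0$ followed by the words born so far, in order of birth. By memorylessness, births occur at the times of a rate-one Poisson process, and the next word is $u\in\partial T_t$ with probability $P_z(u)$. The concatenated words therefore have the law of the source, and they are its LZ78 phrases. We keep the notation $F,G,b,T$ for this process.

**The reference tree.** Fix a large integer $n_0$ and put $\bar F_t\equiv1$ for $t<n_0$. For integers $j\ge n_0$, define recursively
$$\bar F_t=\int_{j-1}^j\mathbb E\,\mathcal K(\bar F_r,\bar T_r)\,dr\qquad(j\le t<j+1).\tag{5.4}$$
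This path of profiles is deterministic. Bars denote the objects built from it.

For either tree we use the continuous-time form of (2.1); see [MR]. Consider a sum of predictable marks $Y_r(u)$ over the births in a time interval of length $t\ge1$. Suppose that throughout the interval
$$\mathbb E\sum_{u\in\partial T_r}P(u)F_r(u)|Y_r(u)|^p\le y^p.$$
Since the total rate is one, the compensated sum $M$ satisfies
$$\big\|\sup|M|\big\|_p\le C_py\sqrt t.\tag{5.5}$$

### 5.3 The reference tree

Say that $u$ has *type* $(s,s')$ if it begins with $s\in S$ and ends with $s'\in S$.

**Lemma 9.** If $n_0$ is large enough, then for all $t\ge n_0-1$ and all $z,s,s'$,
$$\sum_{u\text{ of type }(s,s')}\mathbb P(u\in\partial\bar T_t)P_z(u)\ge cP_z(s).$$
Moreover, $\bar F_t(v)\ge c$ for all $t\ge0$ and $v\in\mathcal L$.

*Proof.* Put $y=\bar G_t(s)\ge n_0-1$, and let $u$ begin with $s$. By (5.1), for each $v\le u$ we have $\bar F(s)\le C\bar F(v)$ at all times. So $\bar G(s)$ increases by at most $CE_v/P(v)$ while $v$ is on the boundary. It follows that $u^-\in\bar T_t$ if $CE^*_{u^-}<y$.

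Also $\bar G_t(u)\le Cy$, so $u\notin\bar T_t$ if $E_u>CyP(u)$. These two events are independent, so
$$\mathbb P(u\in\partial\bar T_t)\ge\Big(1-\frac C{yP(u)}\Big)e^{-CyP(u)} .$$
Here $C$ does not depend on $n_0$. For a large fixed $K_0$, the right side is bounded below when $\kappa K_0/y\le P(u)\le K_0/y$. Choose $n_0$ with $K_0/(n_0-1)\le\kappa$ and apply Lemma 3.

Given $v$, choose $s'$ with $s'v\in\mathcal L$. Then $f_{zu}(v)\ge c$ whenever $u$ ends with $s'$. Summing the first claim over $s$ gives $\mathbb E\mathcal K(\bar F_t,\bar T_t)(v)\ge c$. Now use (5.4). ∎

Since $c\le\bar F\le C$, we have $cE_w/P(w)\le\bar b(w)\le CE_w^*$. For $t\ge1$ it follows that
$$\mathbb P(w\in\bar T_t)\le CtP(w),\qquad\mathbb P(w\notin\bar T_t)\le C_p(tP(w))^{-p}.\tag{5.6}$$
As in Step 1 of Proposition 4, the exit word $U$ of an independent sample satisfies $\mathbb P(P(U)\ge y/t)\le C_py^{-p}$ for every $p$. Therefore
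$$\mathbb E\sum_{u\in\partial\bar T_t}P(u)^{1+p}\le C_pt^{-p}.\tag{5.7}$$

**Lemma 10.** If $|\chi|\le P$ and $t\ge1$, then $\sum_{w\in\bar T_t}\chi(w)$ and $\sum_{u\in\partial\bar T_t}\chi(u)$ differ from their means by $O_*(t^{-1/2})$.

*Proof.* We have
$$\sum_{u\in\partial T}\chi(u)=\chi(\varnothing)+\sum_{w\in T}\Big(\sum_a\chi(wa)-\chi(w)\Big),$$
so it suffices to treat the first sum. Let $\mathcal V_r(T)$ be its expectation when the reference process is started from $T$ at time $r\le t$. The martingale $\mathcal V_r(\bar T_r)-\mathcal V_0(\bar T_0)$ is the compensated sum of the marks
$$Y_r(u)=\mathcal V_r(T\cup\{u\})-\mathcal V_r(T),\qquad T=\bar T_{r-}.$$

To bound the marks, realize the dynamics as follows. Independent infinite words arrive at rate one, with law $P\bar F$ evaluated at their arrival time, and each adds its exit word. Feed the same arrivals to $T$ and to $T\cup\{u\}$.

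The two trees then always differ by exactly one word $v$, which lies on the boundary of the smaller tree. If an arrival does not begin with $v$, both trees add the same word. If it does, the smaller tree adds $v$ and the larger adds a child of $v$. So the discrepancy moves from $v$ to a child at rate $P(v)\bar F(v)\ge cP(v)$.

By (G3), the discrepancy visits boundedly many words with $P(v)\in[2^jy,2^{j+1}y)$, for each $j\ge0$. The total time it spends on words with $P(v)\ge y$ thus has $L^2$ norm at most $C/y$. Its position $v_t$ at time $t$ therefore satisfies
$$\mathbb P(P(v_t)\ge y)\le C(y(t-r))^{-2}.$$
Consequently
$$|Y_r(u)|\le\mathbb EP(v_t)\le\min\Big(P(u),\frac C{t-r}\Big).$$
Use the second bound for $r\le t/2$, and the first together with (5.7) for $r>t/2$. Then (5.5) applies with $y=C/t$. ∎

### 5.4 Balance equations

Define
$$\mathcal C_t=\int_0^t\sum_{u\in\partial T_r}P(u)B_uF_r\,dr=\sum_{u\ne\varnothing}P(u)B_u\big(G_{b(u)\wedge t}-G_{b(u^-)\wedge t}\big),\tag{5.8}$$
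and define $\bar{\mathcal C}_t$ in the same way. Let $\bar N_{s,s'}(t)$ count the words of type $(s,s')$ in $\bar T_t$.

**Lemma 11.** For each $n\ge1$ there is a random variable $Z\ge1$ with $Z=O_*(\sqrt n)$ such that, for all $0\le t\le t'\le n$ and $s,s'\in S$,
$$\Big\|G_t-\sum_{w\in T_t}f_w-\mathcal C_t\Big\|\le Z,\qquad\Big\|\bar G_t-\sum_{w\in\bar T_t}f_w-\bar{\mathcal C}_t\Big\|\le Z,\tag{5.9}$$
$$\bar N_{s,s'}(t')-\bar N_{s,s'}(t)\ge c(t'-t)-Z.\tag{5.10}$$

*Proof.* Call a function-valued process $M_t$ *negligible* if $\sup_{t\le n}\|M_t\|=O_*(\sqrt n)$. For this it suffices that $M_t(\varnothing)$ be bounded and that, uniformly in $v$,
$$\sup_{t\le n}|\nabla M_t(v)|=O_*(\theta^{2|v|}\sqrt n).$$
Indeed, we may bound the supremum over $v$ by the sum of $p$-th powers, and $\sum_v\theta^{p|v|}<\infty$ for large $p$. By (5.5), every compensated sum of profile-valued marks is negligible.

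By (5.2), the sum $\sum_{w\in T_t}f_w$ has compensator $\int_0^t\mathcal K(F_r,T_r)\,dr-\mathcal C_t$. The same holds with bars. To prove (5.9), it remains to show for both trees that $G_t-\int_0^t\mathcal K(F_r,T_r)\,dr$ is negligible.

For the true tree, the sum over births of the profile just before the birth has compensator $G_t$. The sum of the profile just after the birth has compensator $\int_0^t\mathcal K(F_r,T_r)\,dr$. These two sums differ only in their first and last terms.

For the reference tree, (5.4) shows that $\bar G_t-\int_0^t\mathbb E\mathcal K(\bar F_r,\bar T_r)\,dr$ is bounded in norm. Moreover, $\nabla\mathcal K(\bar F_r,\bar T_r)(v)$ is a sum over $u\in\partial\bar T_r$ of deterministic terms bounded by $C\theta^{2|v|}P(u)$. By Lemma 10, it differs from its mean by $O_*(\theta^{2|v|}(1+r)^{-1/2})$. Integrating in $r$ proves the claim.

In the same way, (5.5) and Lemma 10 give
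$$\sup_{t\le n}|\bar N_{s,s'}(t)-\mathbb E\bar N_{s,s'}(t)|=O_*(\sqrt n).$$
By Lemma 9, after time $n_0$ the mean grows at rate at least $cP(s)\bar F_t(s)\ge c$. This gives (5.10). ∎

### 5.5 The comparison estimate

**Proposition 12.** $\ \sup_{u\in\mathcal L}|b(u)\wedge n-\bar b(u)\wedge n|=O_*(\sqrt n)$.

*Proof.* Put $\delta=\sup_{t\le n}\|G_t-\bar G_t\|\le Cn$. The argument is pathwise.

**Step 1: $\delta$ controls the birth times.** Put $\Theta(\varnothing)=0$ and, when $b(u^-)<\infty$,
$$\Theta(u)=G_{b(u^-)}(u)+E_u/P(u).$$
Thus $b(u)$ is the first time at which $G_t(u)$ reaches $\Theta(u)$, and
$$\Theta(u)-\Theta(u^-)=\nabla G_{b(u^-)}(u)+E_u/P(u).$$
The same holds with bars, and the clocks cancel in $\Gamma=\Theta-\bar\Theta$. If $b(u^-)\le n$, then
$$|\Gamma(u)-\Gamma(u^-)|\le\theta^{|u|}\big(\delta+C|b(u^-)-\bar b(u^-)|\big).$$
If $b(v)\le n$, then $\bar F\ge c$ gives
$$c|b(v)-\bar b(v)|\le|\bar G_{b(v)}(v)-\bar\Theta(v)|\le C\delta+|\Gamma(v)|.$$
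Together these give $|\Gamma(u)|+\delta\le(1+C\theta^{|u|})(|\Gamma(u^-)|+\delta)$. Hence, whenever $b(u^-)\le n$,
$$|\Gamma(u)|\le C\delta,\qquad|\Gamma(u)-\Gamma(u^-)|\le C\theta^{|u|}\delta.\tag{5.11}$$

In particular, $|b(u)-\bar b(u)|\le C\delta$ if $b(u)\le n$. If $u\in\partial T_n$, then $G_n(u)<\Theta(u)$. So $\bar G_n(u)\le\bar\Theta(u)+C\delta$, and $\bar b(u)\ge n-C\delta$. This last bound passes to all extensions of $u$. Therefore
$$|b(u)\wedge t-\bar b(u)\wedge t|\le C\delta\qquad(u\in\mathcal L,\ t\le n).\tag{5.12}$$
It remains to prove that $\delta=O_*(\sqrt n)$.

**Step 2: long memory costs only a small multiple of $\delta$.** Fix a depth $R$, to be chosen later. Constants $c,C$ do not depend on $R$.

By (5.1), $0\le\Theta(u)\le C\Theta(u^-)+E_u/P(u)$, and likewise with bars. So up to depth $R$, both $\Theta$ (where defined) and $\bar\Theta$ are bounded by
$$Y_R=C_R\sum_{0<|v|\le R}E_v$$
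for some constant $C_R\ge1$. Put
$$\Xi=Z+Y_R+\theta^R\delta .$$
Summing the increments in (5.11) beyond depth $R$ gives
$$|\Theta(u)-\bar\Theta(u)|\le C\Xi\qquad\text{whenever }b(u^-)\le n.\tag{5.13}$$

By the second bound in (5.3), the term indexed by $u$ in (5.8) has norm at most $CE_u$, for either tree. Use this for $|u|\le R$. For $|u|>R$, use the first bound in (5.3), together with (5.12) and $\sum_{|u|=j}P(u)=1$. For $t,\lambda\in[0,n]$ we obtain
$$\|\mathcal C_t-\bar{\mathcal C}_\lambda\|\le CY_R+C\theta^R(\delta+|t-\lambda|).\tag{5.14}$$

**Step 3: grow the reference tree until it first leaves the true tree.** Fix $t\le n$ and put
$$\lambda=\min\Big(t,\min_{u\in\partial T_t}\bar b(u)\Big),\qquad\ell=t-\lambda,\qquad A=T_t\setminus\bar T_\lambda .$$
By (5.12), $\ell\le C\delta$. Every word with $\bar b(w)<\lambda$ belongs to $T_t$. Birth times are almost surely distinct, so $\bar T_\lambda\setminus T_t$ has at most one element.

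Subtracting the balance equations (5.9) at times $t$ and $\lambda$, and using (5.14), gives
$$\Big\|G_t-\bar G_\lambda-\sum_{w\in A}f_w\Big\|\le C\Xi.\tag{5.15}$$
Evaluating at $\varnothing$ shows that $|A|=\ell+O(\Xi)$. Hence
$$\|G_t-\bar G_t\|\le C(\ell+\Xi).\tag{5.16}$$

For $u\in\partial T_t$ we have $\bar b(u)\ge\lambda$, and (5.13) gives
$$G_t(u)<\Theta(u)\le\bar G_{\bar b(u)}(u)+C\Xi .$$
Combining this with (5.15),
$$\sum_{w\in A}f_w(u)\le C(\bar b(u)-\lambda)+C\Xi\qquad(u\in\partial T_t).\tag{5.17}$$

**Step 4: $\ell\le C\Xi$.** Since $\sum_{s\in S}P(s)f_w(s)=1$, some $s\in S$ satisfies $\sum_{w\in A}f_w(s)\ge|A|$.

If $u\le s$ or $s\le u$, then $f_w(u)\ge cf_w(s)$ by (5.1). By (5.17), every such $u\in\partial T_t$ satisfies
$$\bar b(u)>\lambda':=\lambda+c_1\ell-C_1\Xi,$$
for constants $0<c_1\le1$ and $C_1>0$. If $\lambda'\le\lambda$, we are done. So assume $\lambda<\lambda'\le t$.

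A word that begins with $s$ and lies outside $T_t$ has such a $u$ as a prefix. Therefore every word of $\bar T_{\lambda'}\setminus\bar T_\lambda$ that begins with $s$ belongs to $A$.

Since $\ell>0$, some $u\in\partial T_t$ has $\bar b(u)=\lambda$. Choose $s'\in S$ with $s'u\in\mathcal L$. By (5.10), $A$ contains at least $c(\lambda'-\lambda)-Z$ words of type $(s,s')$, and each of them has $f_w(u)\ge c$. For this $u$, the right side of (5.17) is $C\Xi$. Thus $\lambda'-\lambda\le C\Xi$, and so $\ell\le C\Xi$.

**Conclusion.** Taking the supremum over $t$ in (5.16) gives
$$\delta\le C(Z+Y_R+\theta^R\delta).$$
Choose $R$ with $C\theta^R\le1/2$. Then $\delta\le2C(Z+Y_R)=O_*(\sqrt n)$. ∎

### 5.6 Proof of Theorem 1 for LZ78

Place phrase $i$ in block $q$ if $q^2\le i<(q+1)^2$. Take $x_q=q^2$ and $\bar D_q=\bar T_{q^2}$.

The dictionary used for phrase $i$ has $i$ words, which gives (H1) and bounds the length of each block. Conditions (H3), (H4) and (H5) follow from Lemma 10, (5.6) and Lemma 9 respectively.

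We check (H2). The dictionaries of block $q$ are trees $T_t$ at Poisson arrival times $t$ with $\max|t-q^2|=O_*(q)$. Apply Proposition 12 with $n=2q^2$. It gives $Y=O_*(q)$ such that, on the event $Y\le q^2/2$, every dictionary $D$ of block $q$ satisfies
$$D\triangle\bar D_q\subset\bar T_{q^2+Y}\setminus\bar T_{q^2-Y}.$$

For deterministic $t\ge q^2/4$, the bounds (5.7) and (5.5) give $|\bar T_{t+q}\setminus\bar T_t|_P=O_*(1/q)$. Split according to the value $j$ of $\lceil Y/q\rceil$ and apply Hölder's inequality:
$$\|\Delta_q\mathbf 1_{\{Y\le q^2/2\}}\|_p\le\sum_{j\ge1}\mathbb P(Y\ge(j-1)q)^{1/(2p)}\,\frac{Cj}q\le\frac Cq .$$
The complementary event has probability smaller than any power of $q$, and $\Delta_q=O_*(q^2)$ by counting words. This proves (H2).

Put $\Phi(j)=\sum_{i\le j}\eta_{q(i)}$, interpolated linearly. Its slope at $y$ is at least $1$ and equals $\log(2+y)+O(1)$.

The phrases are distinct, so $c_n\le Cn/\log n$. Apply Proposition 4 with $\gamma_q=1$ and $Q\asymp\sqrt{n/\log n}$. Since $I_{\tau_{c_m}}\le I_m\le I_{\tau_{c_m+1}}$, we obtain
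$$\max_{m\le n}|\Phi(c_m)-I_m|=O_*(\sqrt{n/\log n}).$$

The inverse $\Psi=\Phi^{-1}$ has slope at most $1$, and slope $1/(\log y-\log\log y+O(1))$ at large $y$. In particular, for all $y,y'\ge0$,
$$|\Psi(y)-\Psi(y')|\le n^{1/4}+C|y-y'|/\log n .$$
Hence $\max_{m\le n}|c_m-\Psi(I_m)|=O_*(\sqrt n/\log^{3/2}n)$.

It remains to compare $\Psi(I_m)-\Psi(mh)$ with $(I_m-mh)/\log n$.

* For $m\le n/\log^2n$, the maxima of both quantities are $O_*(\sqrt n/\log^2n)$.
* For larger $m\le n$, we have $cm\le I_m\le Cm$ by (G1) and (G3). The slope of $\Psi$ between $I_m$ and $mh$ is then $1/\log n+O(\log\log n/\log^2n)$. So the maximal difference is $O_*(\sqrt n\log\log n/\log^2n)$.

Thus (4.2) holds with $\alpha_m=\Psi(mh)$. Taking expectations again lets us replace $\alpha_m$ by $\mathbb Ec_m$. Finally, $\Psi(nh)=hn/(\log n-\log\log n+O(1))$. ∎

## 6. Proof of Corollary 2

By (G5), the process $I_n-nh$ satisfies the functional central limit theorem and the law of the iterated logarithm with variance $\sigma^2$ [HH]. It is also $O_*(\sqrt n)$. The error in Theorem 1 is $o(\sqrt n)$ in every $L^p$. This proves parts 1 and 2.

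For part 3, apply Theorem 1 with $p=4$ and $n=2^j$. The maximal error exceeds $\varepsilon\sqrt n$ with probability $O(j^{-2})$, so by Borel–Cantelli it is almost surely $o(\sqrt n)$. For $n/2<m\le n$ we have $\log m/\log n=1+O(1/\log m)$. Hence, almost surely,
$$(c_m-\mathbb Ec_m)\log m=I_m-mh+o(\sqrt m).$$

Finally, write $\Lambda_n=\Lambda(c_n)$ with $\Lambda$ piecewise linear. The slope of $\Lambda$ is $O(\log n)$ on the range of $c_n$. It equals $\log n+O(\log\log n)$ on the part of that range above $\mathbb Ec_n/2$. By Theorem 1, the event $c_n<\mathbb Ec_n/2$ has probability smaller than any power of $n$. Therefore
$$\Lambda_n-\Lambda(\mathbb Ec_n)=(c_n-\mathbb Ec_n)\log n+O_*\Big(\frac{\sqrt n\log\log n}{\log n}\Big)=I_n-nh+O_*\Big(\sqrt{\frac n{\log n}}\Big).$$
Since $I_n=-\log P(X_1^n)+O(1)$, the statement about the redundancy follows. ∎
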